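\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\parskip=\medskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\bs}{\backslash}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\sg}{\operatorname{sg}}
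\newcommand{\ran}{\operatorname{ran}}

\begin{document}
\title[The Riemann hypothesis for non-unitary twists]
{On the Riemann hypothesis for Selberg zeta functions with non-unitary twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\Gamma\bs G/K$ be a compact locally symmetric space of rank one, and let
$\chi$ be a representation of $\Gamma$ in $\U(p,q)$, $p\ge q$. We show that a
proportion of at least $(p-q)/(p+q)$ of the zeros of the twisted Selberg zeta
function lie exactly on the critical line. If $\chi$ is Anosov, this is the true
proportion, and the Riemann hypothesis holds, up to finitely many exceptions, in
an explicit strip around the line. For surfaces we find open sets of
representations for which it holds in the whole critical strip without
exceptions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected simple Lie group of real rank one with finite center, $K$
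a maximal compact subgroup, and $\Gamma\subset G$ a torsion free cocompact
lattice. Put $\widetilde X=G/K$, $X=\Gamma\bs\widetilde X$ and $n=\dim X$. We
scale the metric so that the largest sectional curvature is $-1$, and we write
$\rho$ for the length of the half-sum of the positive roots. For
$\gamma\in\Gamma\setminus\{e\}$ let $l(\gamma)$ be the length of the
corresponding closed geodesic, and $\Theta_\gamma$ the contracting part of its
linear Poincar\'e map. The Selberg zeta function of a finite-dimensional complex
representation $\chi\colon\Gamma\to\GL(V_\chi)$ is defined for $\Re(s)\gg0$ by
\begin{equation}\label{zeta}
Z(s,\chi)=\prod_{\{\gamma\}\ \mathrm{primitive}}\ \prod_{k=0}^\infty
\det\left(\Id-\chi(\gamma)\otimes S^k(\Theta_\gamma)\,e^{-sl(\gamma)}\right).
\end{equation}

For unitary $\chi$ this function satisfies the Riemann hypothesis: its non-real
zeros lie on the critical line $\Re(s)=\rho$. The reason is that they come from
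the eigenvalues of a self-adjoint Laplacian. M\"uller \cite{Mu} extended the
Selberg trace formula to all $\chi$, with the flat Laplacian $\Delta^\#_\chi$ on
the spectral side. This led to the meromorphic continuation of $Z(s,\chi)$ and
of related zeta functions \cite{Sp}, \cite{Sh}, \cite{FS}, \cite{De}. The
non-real zeros are the non-real $s$ for which $s(2\rho-s)$ is an eigenvalue of
$\Delta^\#_\chi$ (see Lemma \ref{divisor}). The number $N(T)$ of zeros with
$0<\Im(s)\le T$ satisfies
\begin{equation}\label{total}
N(T)\sim\dim(V_\chi)\,C_XT^n,\qquad
C_X=\frac{\vol(X)}{(4\pi)^{n/2}\,\Gamma(n/2+1)}.
\end{equation}
Zeros are always counted with multiplicity.

Since $\Delta_\chi^\#$ is not self-adjoint, the argument for the Riemann
hypothesis is lost. In \cite{Mu} two classes of representations are singled out
for which self-adjoint operators remain available: the unitary ones, and the
restrictions of representations of $G$. Beyond these classes, the known results
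confine the zeros, or most of them, to strips. For surfaces such strips were
found by Naud and Spilioti \cite{NS}. For the closely related damped wave
equation, Sj\"ostrand \cite{Sj} and Anantharaman \cite{An} showed that most
eigenfrequencies approach a line, and Klein \cite{Kl} obtained a band
determined by Lyapunov exponents in the vector valued case. The band structure
of Ruelle resonances \cite{FT} is of a similar asymptotic nature. Results of
this kind cannot place a zero exactly on a line.

In this paper we show that exact statements survive for a large class of
non-unitary representations. We call $\chi$ \emph{pseudo-unitary of signature}
$(p,q)$ if it preserves a non-degenerate Hermitian form of this signature.
Changing the sign of the form if necessary, we assume $p\ge q$. Let $N_0(T)$ be
the number of zeros $\rho+it$ of $Z(s,\chi)$ with $0<t\le T$. Our first result is
an analogue of Selberg's positive proportion theorem for the Riemann zeta
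function.

\begin{theo}\label{proportion}
Let $\chi$ be pseudo-unitary of signature $(p,q)$. There is $C>0$ such that for
$T\ge1$ and $0\le T'\le T$,
\[
N_0(T)-N_0(T')\ge(p-q)\,C_X\,(T^n-T'^n)-CT^{n-1}.
\]
In particular, $\liminf_{T\to\infty}N_0(T)/N(T)\ge(p-q)/(p+q)$.
\end{theo}

There is no smallness or discreteness assumption on $\chi$. For example, for
\emph{every} representation $\chi$ of dimension $d$, a proportion of at least
$1/d$ of the zeros of $Z(s,\chi\otimes\bar\chi^*)$ lie on the critical line.

Now let $q\ge1$. Fix $o\in\widetilde X$ and an inner product in $V_\chi$, and
let $\sigma_1\ge\sigma_2\ge\cdots$ denote singular values. Put
\begin{equation}\label{rate}
c(\chi)=\liminf_{\gamma\to\infty}
\frac{\log\sigma_q(\chi(\gamma))}{d(o,\gamma o)}.
\end{equation}
We call $\chi$ \emph{Anosov} if $c(\chi)>0$. By \cite{KLP}, \cite{BPS} this is
the Anosov property of \cite{La}, \cite{GW} with respect to the stabilizer of a
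maximal isotropic subspace. It is an open condition. It holds for all convex
cocompact representations in $\SO(N,1)$ and $\U(N,1)$, for all Hitchin
representations in $\SO(m+1,m)$, and for the adjoint of every Hitchin
representation in $\SL(d,\R)$. The main result is the following.

\begin{theo}\label{main}
Let $\chi$ be pseudo-unitary of signature $(p,q)$ and Anosov, and let
$0<b<c(\chi)$.
\begin{enumerate}
\item[(i)] All but finitely many of the non-real zeros of $Z(s,\chi)$ in the
strip $|\Re(s)-\rho|\le b$ lie on the line $\Re(s)=\rho$.
\item[(ii)] We have
\[
N_0(T)=(p-q)\,C_XT^n+O(T^{n-1}).
\]
On each side of the strip there are $q\,C_XT^n+o(T^n)$ zeros with
$0<\Im(s)\le T$.
\item[(iii)] For large $T$, the root spaces of $\Delta^\#_\chi$ which belong to
the zeros $\rho+it$, $t\ge T$, consist of eigensections. On their closed linear
span the integral of the invariant Hermitian form is an inner product equivalent
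to the $L^2$ inner product, and $\Delta_\chi^\#$ is essentially self-adjoint
with respect to it.
\end{enumerate}
\end{theo}

To see what this says in the simplest case, let $X$ be a hyperbolic surface, and
let $l'$ be the length function of any other hyperbolic metric on it. The
holonomy of the second metric in $\SO(2,1)$ has the zeta function
\begin{equation}\label{twometrics}
\prod_{\{\gamma\}}\prod_{k=0}^\infty
\bigl(1-e^{l'(\gamma)-(s+k)l(\gamma)}\bigr)
\bigl(1-e^{-(s+k)l(\gamma)}\bigr)
\bigl(1-e^{-l'(\gamma)-(s+k)l(\gamma)}\bigr).
\end{equation}
However far apart the two metrics are, asymptotically one third of the zeros of
(\ref{twometrics}) lie on $\Re(s)=1/2$, and all but finitely many of the others
keep a fixed distance from this line.

The exceptions in Theorem \ref{main}(i) can be excluded on open sets of
representations.

\begin{theo}\label{exact}
Let $X=\Gamma\bs\bH^2$, let $N\ge2$, and let
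$\chi_0\colon\Gamma\to\SO(2,1)\subset\U(N,1)$ be the holonomy of $X$. There is a
neighborhood of $\chi_0$ in $\Hom(\Gamma,\U(N,1))$ such that for every $\chi$ in
it, every non-real zero of $Z(s,\chi)$ with $0\le\Re(s)\le1$ has real part
$1/2$.
\end{theo}

By Theorem \ref{main}(ii) the restriction to a strip is necessary, and the
constant in Theorem \ref{proportion} is optimal. We do not know the true
proportion for general pseudo-unitary $\chi$, nor whether the exceptions in
Theorem \ref{main}(i) can occur.

We now describe the method. The invariant form gives an indefinite Hermitian
form $[\cdot,\cdot]$ on sections, and $\Delta^\#_\chi$ is symmetric with respect
to it. So each real eigenvalue has a signature in the sense of M.\,G.\,Krein (see
\cite{GLR}), while an eigensection $u$ with a non-real eigenvalue satisfies
$[u,u]=0$. The sum of the signatures is stable under finite rank perturbations,
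even if the eigenvalues themselves are not. We show that it obeys a Weyl law with
constant $(p-q)C_X$, which gives Theorem \ref{proportion}. The removal of a
spectral window in this argument follows Markus and Matsaev \cite{Mk}. A Weyl law
for a signed count of real eigenvalues was obtained earlier, for interior
transmission eigenvalues, by Lakshtanov and Vainberg \cite{LV}.

In the Anosov case we encode the hyperbolicity of parallel transport by a
Lyapunov form, as Lewowicz \cite{Le} did for Anosov diffeomorphisms. Its
quantization gives a positive commutator estimate, which shows that
$[u,u]\ge\delta\|u\|^2$ for all high eigensections in the strip. Thus an
asymptotic estimate has an exact consequence: the eigenvalue is real. Both
arguments work on any closed Riemannian manifold.

Section \ref{prelim} contains the basic facts about the operator. The signed
Weyl law is proved in section \ref{signed} and the positivity estimate in section
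\ref{positive}. In section \ref{rank1} we deduce Theorems \ref{proportion} and
\ref{main}. Section \ref{examples} contains examples and the proof of Theorem
\ref{exact}.

\section{The Laplacian of a pseudo-unitary connection}\label{prelim}

In sections \ref{prelim}--\ref{positive}, $X$ is any closed Riemannian manifold
of dimension $n\ge 2$, and $C_X$ is given by (\ref{total}). Let $E\to X$ be a
complex vector bundle with a non-degenerate Hermitian fiber form $[\cdot,\cdot]$
of signature $(p,q)$, $p\ge q$, and let $\nabla$ be a connection which preserves
the form. The main example is the flat bundle $E_\chi$ of a pseudo-unitary
representation. Its tensor product with a Hermitian bundle with Hermitian
connection is another, so the twisted Bochner-Laplace operators
$\Delta^\#_{\tau,\chi}$ of \cite{Mu} are included.

Choose a smooth orthogonal splitting $E=E^+\oplus E^-$ into a positive and a
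negative subbundle, and let $J=\pm\Id$ on $E^\pm$. Then
$\langle v,w\rangle=[Jv,w]$ is a Hermitian fiber metric. We use the same symbols
for the integrals of both forms over $X$. Write
\[
\nabla=\nabla^0+\omega,\qquad \nabla^0=\tfrac12(\nabla+J\nabla J).
\]
The connection $\nabla^0$ preserves $J$ and both forms. The 1-form $\omega$ is
skew for $[\cdot,\cdot]$ and anticommutes with $J$. Hence its values are
self-adjoint for $\langle\cdot,\cdot\rangle$. Fix $\lambda_0\in\R$ and put
\[
P=-\Tr(\nabla^2)-\lambda_0,\qquad A=(\nabla^0)^*\nabla^0+1,\qquad
\Lambda=A^{1/2},\qquad B=P-A.
\]
The operator $A$ is self-adjoint and commutes with $J$. The operator $B$ is of
first order, with principal symbol $-2i\omega(\xi)$. Here and below we identify
$T^*X$ with $TX$. Integration by parts gives
\begin{equation}\label{symm}
[Pu,v]=[u,Pv],\qquad u,v\in C^\infty(X,E).
\end{equation}
Thus $B^*=JBJ$, and there is $C_0>0$ with
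\begin{equation}\label{subord}
\|B\Lambda^{-1}\|=\|\Lambda^{-1}B\|\le C_0.
\end{equation}
If $|a-z|>C_0\sqrt a$ for all $a\in\spec(A)$, then $\|B(A-z)^{-1}\|<1$, and so
$P-z$ is invertible. Therefore
\begin{equation}\label{parabola}
\spec(P)\subset\Omega:=\{z\in\C\colon |a-z|\le C_0\sqrt a\ \text{ for some }
a\ge1\}.
\end{equation}
In particular, $|\Im(\nu)|\le C_0$ whenever $\nu^2\in\spec(P)$.

We use the following facts from \cite[\S2]{Mu}. The spectrum of $P$ is discrete.
The root space $V_\lambda$ of an eigenvalue $\lambda$ consists of smooth sections
and has finite dimension $m(\lambda)$. The root spaces span a dense subspace of
$L^2(X,E)$, and
\begin{equation}\label{weyl}
\sum_{|\lambda|\le T^2}m(\lambda)=(p+q)\,C_XT^n+o(T^n).
\end{equation}

\begin{lem}\label{orth}
We have $[V_\lambda,V_\mu]=0$ unless $\mu=\bar\lambda$, and the pairing of
$V_\lambda$ with $V_{\bar\lambda}$ is non-degenerate. In particular,
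$m(\lambda)=m(\bar\lambda)$.
\end{lem}
\begin{proof}
Choose $k$ with $(P-\lambda)^kV_\lambda=0$. By (\ref{symm}), $V_\lambda$ is
orthogonal to $(P-\bar\lambda)^kV_\mu$, and this space equals $V_\mu$ if
$\mu\ne\bar\lambda$. A vector in $V_\lambda$ which is orthogonal to
$V_{\bar\lambda}$ is therefore orthogonal to all root spaces. By density it is
zero.
\end{proof}

For a Hermitian form on a finite-dimensional space, let $\sg$ denote the number
of its positive squares minus the number of its negative squares. For a real
eigenvalue $\lambda$, let $\sg(\lambda)$ be this number for the restriction of
$[\cdot,\cdot]$ to $V_\lambda$. Then
\begin{equation}\label{sgm}
|\sg(\lambda)|\le m(\lambda).
\end{equation}

\section{The signed counting function}\label{signed}

For $\mu\in\R$ put
\[
N_{\sg}(\mu)=\sum_{\lambda\in\spec(P)\cap(-\infty,\mu]}\sg(\lambda).
\]
The sum is finite by (\ref{parabola}). We compare it with the counting functions
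of $A$ by a reduction to finite dimensions.

\begin{lem}\label{finite}
Let $W$ be a finite-dimensional space with a non-degenerate Hermitian form
$[\cdot,\cdot]$. Let $L$ be an endomorphism which is symmetric for this form and
has no eigenvalue on the line $\Re(z)=\mu$. Let $W_<$ be the sum of its root
spaces with $\Re(z)<\mu$. Then
\[
2\sg\bigl([\cdot,\cdot]|_{W_<}\bigr)=\sg[\cdot,\cdot]-\sg[(L-\mu)\cdot,\cdot].
\]
\end{lem}
\begin{proof}
Let $W_>$ be the sum of the other root spaces. As in Lemma \ref{orth}, the
decomposition $W=W_<\oplus W_>$ is orthogonal for both forms. For $0\le t\le1$
the symmetric operator $(1-t)+t(L-\mu)$ is invertible on $W_>$, because its
eigenvalues have positive real part. Hence $[(L-\mu)\cdot,\cdot]$ and
$[\cdot,\cdot]$ have the same signature on $W_>$. In the same way, they have
opposite signatures on $W_<$. The formula follows by subtraction.
\end{proof}

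Let $N_\pm(\mu)$ be the number of eigenvalues $\le\mu$ of $A$ in $L^2(X,E^\pm)$.
Let $r(\mu)$ be the number of eigenvalues $a$ of $A$ with
$|a-\mu|\le C_0\sqrt a$.

\begin{prop}\label{compare}
Suppose that neither $A$ nor $P$ has an eigenvalue with real part $\mu$. Then
\[
\bigl|N_{\sg}(\mu)-N_+(\mu)+N_-(\mu)\bigr|\le r(\mu).
\]
\end{prop}
\begin{proof}
The set $\Omega\cap\{\Re(z)\le\mu\}$ is bounded. Choose a rectangle which
contains it, has its right side on $\Re(z)=\mu$, and has its other sides disjoint
from $\Omega$. Let $\Pi$ be the Riesz projection of $P$ for this contour. Its
range is the sum of the $V_\lambda$ with $\Re(\lambda)<\mu$. By Lemma \ref{orth}
the form is non-degenerate on $\ran\Pi$. For non-real $\lambda$ it has signature
zero on $V_\lambda\oplus V_{\bar\lambda}$, since $V_\lambda$ is isotropic. So its
signature on $\ran\Pi$ is $N_{\sg}(\mu)$.

For $k>\mu$ let $Q_k$ be the spectral projection of $A$ for $[0,k]$, and put
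$P_k=A+Q_kBQ_k$. Since $Q_k$ commutes with $J$ and $\Lambda$, the operator $P_k$
satisfies (\ref{symm}) and (\ref{parabola}). Since $BA^{-1}$ is compact,
\[
\|(P-P_k)A^{-1}\|=\|BA^{-1}-Q_kBA^{-1}Q_k\|\to0,\qquad k\to\infty.
\]
So for large $k$ the resolvent of $P_k$ exists on the contour, and it converges
there uniformly to that of $P$. Hence the Riesz projections $\Pi_k$ of $P_k$
converge to $\Pi$ in norm. For large $k$ the map
$\Pi_k\colon\ran\Pi\to\ran\Pi_k$ is an isomorphism, and the forms
$[\Pi_k\cdot,\Pi_k\cdot]$ converge to the non-degenerate form on $\ran\Pi$. Thus
the signature on $\ran\Pi_k$ is $N_{\sg}(\mu)$.

Fix such a $k$ and put $W=\ran Q_k$. On $W^\perp$ we have $P_k=A>\mu$, so
$\ran\Pi_k\subset W$. Define Hermitian forms on $W$ by
\[
f_t=[(A-\mu+tB)\cdot,\cdot],\qquad0\le t\le1.
\]
Applying Lemma \ref{finite} to $P_k|_W$ and to $A|_W$, we get
\begin{equation}\label{diff}
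2\bigl(N_{\sg}(\mu)-N_+(\mu)+N_-(\mu)\bigr)=\sg f_0-\sg f_1.
\end{equation}
Let $W'\subset W$ be the sum of the eigenspaces of $A$ in $W$ with
$|a-\mu|>C_0\sqrt a$. It is invariant under $A$ and $J$. For $0\ne w\in W'$ we
have
\[
\|Bw\|\le C_0\|\Lambda w\|<\|(A-\mu)w\|.
\]
It follows that $f_t(w,J(A-\mu)w)\ne0$. Thus each $f_t$ is non-degenerate on
$W'$, and $f_0$, $f_1$ have the same signature there. The codimension of $W'$ is
at most $r(\mu)$, and restriction to a hyperplane changes a signature by at most
one. Hence $|\sg f_0-\sg f_1|\le2r(\mu)$. Now use (\ref{diff}).
\end{proof}

\begin{theo}\label{signedweyl}
As $T\to\infty$,
\[
N_{\sg}(T^2)=(p-q)\,C_XT^n+O(T^{n-1}).
\]
\end{theo}
\begin{proof}
The restrictions of $A$ to $E^\pm$ are self-adjoint operators with principal
symbol $|\xi|^2\Id$. The Weyl law with sharp remainder \cite{Ho}, \cite{Iv} gives
\[
N_+(T^2)=p\,C_XT^n+O(T^{n-1}),\qquad N_-(T^2)=q\,C_XT^n+O(T^{n-1}).
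\]
The inequality $|a-T^2|\le C_0\sqrt a$ implies $|\sqrt a-T|\le C_0$. Hence
$r(T^2)=O(T^{n-1})$. Proposition \ref{compare} gives the assertion for $T$
outside a discrete set. It extends to all $T$ because $N_{\sg}$ is continuous
from the right.
\end{proof}

\section{Positivity of the eigensections}\label{positive}

Let $\pi\colon SX\to X$ be the unit tangent bundle. Parallel transport along
geodesics with respect to $\nabla$ defines a linear flow $\Phi_t$ on $\pi^*E$
which covers the geodesic flow. Throughout this section we fix $0<b<c$ and make
the following assumption.

\begin{itemize}
\item[$(\mathrm A_c)$] There are a continuous $\Phi_t$-invariant subbundle
$E^s\subset\pi^*E$ of rank $q$ and a constant $C$ such that
$|\Phi_tv|\le Ce^{-ct}|v|$ for all $v\in E^s$ and $t\ge0$.
\end{itemize}

We identify a Hermitian form $h$ on $\pi^*E$ with a self-adjoint endomorphism by
$h(v)=\langle hv,v\rangle$. We put $\dot h(v)=\frac{d}{dt}\big|_{t=0}h(\Phi_tv)$.

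\begin{lem}\label{lyapunov}
There are a smooth Hermitian form $h$ on $\pi^*E$ and $\delta>0$ such that
\begin{equation}\label{lyap}
\dot h-2\beta h+J\ge3\delta\qquad\text{for all }\beta\in[-b,b].
\end{equation}
\end{lem}
\begin{proof}
Put $E^u_{(x,\xi)}=E^s_{(x,-\xi)}$. This subbundle is invariant and is
contracted in the same way by $\Phi_{-t}$. A vector $v\in E^s\cap E^u$ satisfies
$|v|\le C^2e^{-2ct}|v|$ for all $t\ge0$, so $E^s\cap E^u=0$. Both subbundles are
isotropic, because $\Phi_t$ preserves $[\cdot,\cdot]$. Having rank $q$, they are
maximal isotropic. So no non-zero vector in one of them is orthogonal to the
other one. Hence the form is non-degenerate of signature $(q,q)$ on
$E^u\oplus E^s$, and it is \emph{positive definite} on the orthogonal complement
$E^0$. We obtain a continuous invariant splitting
\[
\pi^*E=E^u\oplus E^0\oplus E^s,\qquad v=v_u+v_0+v_s,
\]
and
\begin{equation}\label{lower}
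[v,v]=[v_0,v_0]+2\Re[v_u,v_s]\ge[v_0,v_0]-|v_u|^2-|v_s|^2.
\end{equation}
Define continuous non-negative forms by
\[
h_u(v)=\int_0^\infty e^{2bt}|\Phi_{-t}v_u|^2\,dt,\qquad
h_s(v)=\int_0^\infty e^{2bt}|\Phi_{t}v_s|^2\,dt.
\]
Then $\dot h_u(v)=|v_u|^2+2bh_u(v)$ and $\dot h_s(v)=-|v_s|^2-2bh_s(v)$. Put
$h_0=2(h_u-h_s)$. For $|\beta|\le b$ we get from (\ref{lower})
\[
\dot h_0(v)-2\beta h_0(v)+[v,v]\ge|v_u|^2+|v_s|^2+[v_0,v_0].
\]
By compactness the right hand side is $\ge4\delta|v|^2$ for some $\delta>0$.

It remains to smooth $h_0$. For a smooth form $h_1$ and $\tau>0$ put
$h=\tau^{-1}\int_0^\tau h_1\circ\Phi_t\,dt$. Then $h$ is smooth and
$\dot h=\tau^{-1}(h_1\circ\Phi_\tau-h_1)$. Choose first $\tau$ small and then
$h_1$ uniformly close to $h_0$. Since $h_0$ and $\dot h_0$ are continuous, $h$
and $\dot h$ are then uniformly as close to $h_0$ and $\dot h_0$ as we wish.
\end{proof}

Extend $h$ to $T^*X\setminus0$ so that it is homogeneous of degree $0$. Let $H$
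be a self-adjoint classical pseudo-differential operator of order $0$ with
principal symbol $h$. Fix $0<\varepsilon\le1$ with
$\varepsilon\|H\|\le\delta/2$.

\begin{lem}\label{symbol}
The operator $\frac1{2i}(HP-P^*H)$ has order $1$ and principal symbol
$|\xi|\dot h$.
\end{lem}
\begin{proof}
Since $A$ has scalar principal symbol, $HA-AH$ has order $1$. We compute at a
point $x$, in normal coordinates and in a unitary frame which is
$\nabla^0$-parallel along the rays from $x$. Then the first order part of $A$
vanishes at $x$. So the principal symbol of $\frac1{2i}(HA-AH)$ at $x$ is the
Poisson bracket $\frac12\{|\xi|^2,h\}$. For $|\xi|=1$ this is the
$\nabla^0$-derivative $h'$ of $h$ along the geodesic flow. The principal symbol
of $\frac1{2i}(HB-B^*H)$ is $-h\omega(\xi)-\omega(\xi)h$. On the other hand, a
$\nabla$-parallel section along the geodesic satisfies
$\nabla^0_\xi v=-\omega(\xi)v$. Hence
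$\dot h=h'-h\omega(\xi)-\omega(\xi)h$ for $|\xi|=1$.
\end{proof}

We state the main estimate in a form which is uniform under small perturbations.

\begin{prop}\label{estimate}
There is $T_0>0$ with the following property. Let $B'$ be a first order
differential operator which is symmetric for $[\cdot,\cdot]$ and satisfies
$\|B'\Lambda^{-1}\|\le\varepsilon$. If
\[
(P+B')u=(\alpha+i\beta)^2u,\qquad\alpha\ge T_0,\quad|\beta|\le b,
\]
then $[u,u]\ge\delta\|u\|^2$.
\end{prop}
\begin{proof}
Consider the symmetric first order operator
\[
L_\beta=\frac1{2i}(HP-P^*H)-\beta(H\Lambda+\Lambda H)+J\Lambda.
\]
By Lemma \ref{symbol} and (\ref{lyap}), its principal symbol is
$|\xi|(\dot h-2\beta h+J)\ge3\delta|\xi|$. G\aa rding's inequality gives
\begin{equation}\label{garding}
\langle L_\beta u,u\rangle\ge2\delta\langle\Lambda u,u\rangle-C\|u\|^2,
\qquad u\in C^\infty(X,E).
\end{equation}
Since $L_\beta$ is affine in $\beta$, a constant $C$ which works for
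$\beta=\pm b$ works for all $|\beta|\le b$.

Now let $u$ be as in the statement with $\|u\|=1$, and put
$\lambda=(\alpha+i\beta)^2$. The implied constants below do not depend on $u$,
$\alpha\ge0$, $\beta$ or $B'$. The eigenvalue equation can be written as
\[
(\Lambda-\alpha)u=(\Lambda+\alpha)^{-1}(\lambda-\alpha^2-B-B')u.
\]
We have $|\lambda-\alpha^2|\le2b\alpha+b^2$. As in (\ref{subord}), we have
$\|\Lambda^{-1}(B+B')\|\le C_0+1$. Hence
\begin{equation}\label{local}
\|(\Lambda-\alpha)u\|=O(1).
\end{equation}
Since $\Im(\lambda)=2\alpha\beta$, the three terms of
$\langle L_\beta u,u\rangle$ are
\begin{align*}
\Im\langle Pu,Hu\rangle&=2\alpha\beta\langle Hu,u\rangle
-\Im\langle B'u,Hu\rangle,\\
-2\beta\Re\langle\Lambda u,Hu\rangle&=-2\alpha\beta\langle Hu,u\rangle+O(1),\\
\langle J\Lambda u,u\rangle&=\alpha[u,u]+O(1).
\end{align*}
Moreover, (\ref{local}) gives $\langle\Lambda u,u\rangle=\alpha+O(1)$ and
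\[
|\langle B'u,Hu\rangle|\le\varepsilon\|H\|\,\|\Lambda u\|
\le\delta\alpha/2+O(1).
\]
Inserting this into (\ref{garding}), we get
$\alpha[u,u]\ge\frac32\delta\alpha-O(1)$. The proposition follows.
\end{proof}

\begin{theo}\label{real}
Let $\lambda=\nu^2$ be an eigenvalue of $P$ with $\Re(\nu)\ge T_0$ and
$|\Im(\nu)|\le b$. Then $\nu$ is real, $V_\lambda$ consists of eigensections, and
$\sg(\lambda)=m(\lambda)$.
\end{theo}
\begin{proof}
Let $u\ne0$ be an eigensection. By Proposition \ref{estimate} with $B'=0$ we have
$[u,u]>0$. By (\ref{symm}), $\lambda[u,u]=\bar\lambda[u,u]$. So $\lambda$ is
real, and so is $\nu$. If $u=(P-\lambda)w$ for some $w\in V_\lambda$, then
$[u,u]=[w,(P-\lambda)u]=0$, which is impossible. Hence $V_\lambda$ is the
eigenspace, and the form is positive definite on it.
\end{proof}

Eigensections with different eigenvalues need not be orthogonal in $L^2$. So a
further argument is needed to get uniform positivity on their span. For
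$T\ge T_0$ let $\cH(T)$ be the closed linear span of the $V_\lambda$ with
$\lambda$ real and $\lambda\ge T^2$.

\begin{theo}\label{selfadjoint}
For sufficiently large $T$ there is $\delta'>0$ such that
\[
\delta'\|u\|^2\le[u,u]\le\|u\|^2,\qquad u\in\cH(T).
\]
Thus $(\cH(T),[\cdot,\cdot])$ is a Hilbert space with an orthonormal basis of
eigensections of $P$, and $P$ is essentially self-adjoint on their linear span.
\end{theo}
\begin{proof}
The upper bound is clear. Choose $c_1>0$ such that the spectrum of $P+c_1$ lies
in $\Re(z)>0$, and let $R$ be the principal square root of $P+c_1$. By \cite{See}
it is a classical pseudo-differential operator with principal symbol $|\xi|\Id$.
Therefore $R-R^*$ and $Y=\frac1i(HR-R^*H)$ have order $0$. We have
\[
YR+R^*Y=\frac1i(HP-P^*H).
\]
By Lemma \ref{symbol}, the principal symbol of $Y$ is $\dot h$. So (\ref{lyap})
with $\beta=0$ and G\aa rding's inequality give
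\[
\langle Yu,u\rangle+[u,u]\ge2\delta\|u\|^2-C\|\Lambda^{-1/2}u\|^2.
\]
By Lemma \ref{orth}, the intersection of the decreasing family $\cH(T)$ is
$[\cdot,\cdot]$-orthogonal to all root spaces, so it is zero. Hence the
orthogonal projections onto $\cH(T)$ tend strongly to zero. Since
$\Lambda^{-1/2}$ is compact, its norm on $\cH(T)$ tends to zero. So for large
$T$,
\begin{equation}\label{mourre}
\langle Yu,u\rangle+[u,u]\ge\delta\|u\|^2,\qquad u\in\cH(T).
\end{equation}

Let $u=\sum_ju_j$ be a finite sum of eigensections with distinct real eigenvalues
$\lambda_j\ge T^2$. Put
\[
u(t)=\sum_je^{-it\sqrt{\lambda_j+c_1}}\,u_j,\qquad y(t)=\|u(t)\|^2,\qquad
g(t)=\langle Hu(t),u(t)\rangle.
\]
Then $u'(t)=-iRu(t)$, and so $g'(t)=\langle Yu(t),u(t)\rangle$. The function $y$
is bounded, $|g|\le\|H\|y$, and $[u(t),u(t)]=[u,u]$ by Lemma \ref{orth}. Apply
(\ref{mourre}) to $u(t)$, multiply by $e^{-\varepsilon|t|}$ and integrate by
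parts. This gives
\[
\delta\int_\R e^{-\varepsilon|t|}y(t)\,dt\le
\varepsilon\|H\|\int_\R e^{-\varepsilon|t|}y(t)\,dt+\frac2\varepsilon[u,u].
\]
Put $\kappa=\|R-R^*\|$. Then $|y'|\le\kappa y$, so
$y(t)\ge e^{-\kappa|t|}\|u\|^2$. Since $\varepsilon\|H\|\le\delta/2$, we obtain
\[
[u,u]\ge\frac{\delta\varepsilon}{2(\kappa+\varepsilon)}\|u\|^2.
\]
By Theorem \ref{real} such sums $u$ are dense in $\cH(T)$, which proves the
inequality. The remaining assertions hold because the eigenspaces are mutually
$[\cdot,\cdot]$-orthogonal and the eigenvalues are real.
\end{proof}

\section{The rank one case}\label{rank1}

We return to the setting of the introduction and take $E=E_\chi$ and
$P=\Delta^\#_\chi-\rho^2$. Write the eigenvalues of $P$, repeated according to
algebraic multiplicity, as $\nu_j^2$ with $\Re(\nu_j)\ge0$. The next lemma is a
standard consequence of the trace formula (compare \cite{Sp}, \cite{FS}). We
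include Gangolli's argument \cite{Ga} in order to cover all rank one spaces.

\begin{lem}\label{divisor}
The function $Z(s,\chi)$ extends holomorphically to the half-planes
$\pm\Im(s)>0$. Its zeros there, with multiplicities, are the points
$\rho\pm i\nu_j$ with $\Re(\nu_j)>0$.
\end{lem}
\begin{proof}
For $\gamma\ne e$ let $\gamma_0$ be the primitive element of which $\gamma$ is a
positive power, and put $D(\gamma)=e^{\rho l(\gamma)}\det(\Id-\Theta_\gamma)$.
Let $g\in C^\infty_c(\R)$ be even and $\varphi(\nu)=\int_\R g(t)e^{it\nu}dt$. The
trace formula \cite[Theorem 1.1]{Mu} reads
\begin{equation}\label{traceformula}
\sum_j\varphi(\nu_j)=\int_\R\varphi(\nu)w(\nu)\,d\nu+
\sum_{\{\gamma\}\ne e}\tr\chi(\gamma)\frac{l(\gamma_0)}{D(\gamma)}\,
g(l(\gamma)).
\end{equation}
Here $w$ is a constant multiple of the spherical Plancherel density. It is an
even meromorphic function of polynomial growth on $\R$, with poles only on
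$i\R\setminus\{0\}$ \cite{Ga}.

Choose $\eta\in C^\infty([0,\infty))$ which vanishes near $0$ and equals $1$ for
$t\ge\min_{\gamma\ne e}l(\gamma)$. Put
$\Psi(z)=\int_0^\infty\eta'(t)e^{-zt}dt$. This function is entire, it is rapidly
decreasing in vertical strips, and $\Psi(0)=1$. For $g(t)=\eta(|t|)e^{-z|t|}$ we
have
\[
\varphi(\nu)=\frac{\Psi(z+i\nu)}{z+i\nu}+\frac{\Psi(z-i\nu)}{z-i\nu}.
\]
If $\Re(z)$ is large, (\ref{traceformula}) extends to this $g$ by truncation and
dominated convergence. Indeed, the $\Im(\nu_j)$ are bounded and (\ref{weyl})
holds, while $\tr\chi(\gamma)$ and the number of closed geodesics grow at most
exponentially with the length. By (\ref{zeta}), the sum over $\{\gamma\}$ is the
logarithmic derivative of $Z(s,\chi)$ at $s=\rho+z$. Thus
\[
\frac{Z'}{Z}(\rho+z,\chi)=\sum_j\sum_\pm\frac{\Psi(z\pm i\nu_j)}{z\pm i\nu_j}
-2I(z),\qquad I(z)=\int_\R\frac{\Psi(z+i\nu)}{z+i\nu}\,w(\nu)\,d\nu.
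\]
The series is meromorphic in $\C$, and each term has one simple pole with residue
$1$. The integral $I(z)$ is holomorphic for $\Re(z)\ne0$. Its continuation from
$\Re(z)>0$ to $\Re(z)<0$ is $I(z)+2\pi w(iz)$, which has only real poles. The
lemma follows by integration.
\end{proof}

Together with (\ref{parabola}) and (\ref{weyl}), this gives (\ref{total}). The
zero $\rho+i\nu_j$ has real part $\rho-\Im(\nu_j)$. So it lies on the critical
line if and only if $\nu_j$ is real.

\begin{proof}[Proof of Theorem \ref{proportion}]
By Lemma \ref{divisor} and (\ref{sgm}),
\[
N_0(T)-N_0(T')=\sum_{\lambda\in\spec(P)\cap(T'^2,T^2]}m(\lambda)\ge
N_{\sg}(T^2)-N_{\sg}(T'^2).
\]
Now apply Theorem \ref{signedweyl} and (\ref{total}).
\end{proof}

To verify $(\mathrm A_c)$ we use the theorem of Bochi and Gourmelon
\cite[Theorem A]{BG}; see \cite[\S2]{BPS} for flows. Let $\Phi_t$ be a continuous
linear flow on a vector bundle over a compact space, and suppose that
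$\sigma_{p+1}(\Phi_t)/\sigma_p(\Phi_t)$ tends to zero exponentially as
$t\to\infty$, uniformly over the base. Then the bundle has a continuous invariant
splitting $E'\oplus E''$, with $E'$ of rank $p$, such that
$|\Phi_tv''|/|\Phi_tv'|$ tends to zero exponentially and uniformly for unit
vectors $v'\in E'$, $v''\in E''$ in the same fiber. The splitting is unique, so it
is complex if the flow is complex linear.

\begin{lem}\label{anosov}
If $0<c<c(\chi)$, then $E_\chi$ satisfies $(\mathrm A_c)$.
\end{lem}
\begin{proof}
Lift a geodesic segment of length $t$ to $\widetilde X$. Its end points are
within bounded distance of points $\gamma_1o$ and $\gamma_2o$. Put
$\gamma=\gamma_2^{-1}\gamma_1$. Then $d(o,\gamma o)=t+O(1)$, and the singular
values of $\Phi_t$ agree with those of $\chi(\gamma)$ up to bounded factors. By
(\ref{rate}) we get $\sigma_q(\Phi_t)\ge C^{-1}e^{ct}$.

Since $\Phi_t$ preserves the form, the Cartan decomposition of $\U(p,q)$ shows
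that $\sigma_p(\Phi_t)\ge1$ and $\sigma_{p+1}(\Phi_t)=\sigma_q(\Phi_t)^{-1}$. So
the theorem just quoted applies, and $E''$ has rank $q$. Choose a metric for
which $E'$ and $E''$ are orthogonal. This changes singular values by bounded
factors. For this metric and large $t$, the $q$ smallest singular values of
$\Phi_t$ are those of $\Phi_t|_{E''}$. Hence $\|\Phi_t|_{E''}\|=O(e^{-ct})$, and
we can take $E^s=E''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $c$ with $b<c<c(\chi)$. By Lemma \ref{anosov} the results of section
\ref{positive} apply. Only finitely many $\nu_j$ have $\Re(\nu_j)<T_0$. So (i)
follows from Theorem \ref{real} and Lemma \ref{divisor}. Theorem \ref{real} also
shows that $N_0(T)=N_{\sg}(T^2)+O(1)$. Together with Theorem \ref{signedweyl}
this gives the first part of (ii). By (i) and (\ref{total}), there are
$2q\,C_XT^n+o(T^n)$ zeros outside the strip with $0<\Im(s)\le T$. By Lemma
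\ref{orth} they are symmetric with respect to the critical line. This proves the
second part of (ii). Finally, (iii) is contained in Theorems \ref{real} and
\ref{selfadjoint}.
\end{proof}

\section{Examples and deformations of the holonomy}\label{examples}

We first list some representations to which the theorems apply.

\noindent
\emph{(a) Tensor products.} Let $\chi$ be any representation of dimension $d$.
The formula $[v\otimes\bar\phi,w\otimes\bar\psi]=\psi(v)\overline{\phi(w)}$
defines an invariant Hermitian form on $V_\chi\otimes\bar V_\chi^*$. In the
standard basis its matrix is that of the flip of the two factors, so $p-q=d$.
Theorem \ref{proportion} gives the proportion $1/d$ stated in the introduction.

\noindent
\emph{(b) Convex cocompact representations.} For $g\in\U(N,1)$ the number
$\log\sigma_1(g)$ is the displacement of the base point of complex hyperbolic
space. So $\chi\colon\Gamma\to\U(N,1)$ is Anosov if and only if its orbit map is
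a quasi-isometric embedding. This covers all quasi-Fuchsian representations of
surface groups, and small bending deformations of lattices in $\SO(n,1)$ inside
$\SO(n+1,1)$. The proportion of zeros on the critical line is $(N-1)/(N+1)$.

In the case of (\ref{twometrics}), suppose that the identity is homotopic to an
$L$-Lipschitz map from the second metric to the first. Then $c(\chi)\ge1/L$. If
$L<2$, Theorem \ref{main}(i) applies to the whole strip $0\le\Re(s)\le1$.

\noindent
\emph{(c) Hitchin representations.} Let $X$ be a surface and
$\chi_1\colon\Gamma\to\SL(d,\R)$ a Hitchin representation. All the ratios
$\sigma_j/\sigma_{j+1}$ of $\chi_1(\gamma)$ grow exponentially in $d(o,\gamma o)$
\cite{La}, \cite{GW}. The adjoint representation on $\mathfrak{sl}(d,\C)$
preserves the form $\tr(Y_1\bar Y_2)$, for which $q=d(d-1)/2$ and $p-q=d-1$. We
have $\sigma_q(\Ad g)=\min_j\sigma_j(g)/\sigma_{j+1}(g)$. So $\Ad\circ\chi_1$ is
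Anosov, and the proportion is $1/(d+1)$. If $d=2m+1$ and $\chi_1$ takes values in
$\SO(m+1,m)$, then $\chi_1$ itself is Anosov, and the proportion is $1/d$.

We turn to Theorem \ref{exact}. Let $X=\Gamma\bs\bH^2$ and let $\chi_0$ be as in
that theorem. By (b) we have $c(\chi_0)=1$.

\begin{lem}\label{base}
Let $u\ne0$ be an eigensection of $\Delta^\#_{\chi_0}$ with eigenvalue $s(1-s)$,
where $0\le\Re(s)\le1$. Then $[u,u]>0$.
\end{lem}
\begin{proof}
The form is positive on the trivial summand $\C^{N-2}$ of $\chi_0$, so we may
assume that $N=2$. Realize $\bH^2$ as the hyperboloid in $\R^{2,1}$, with
position vector $x$. A section of $E_{\chi_0}$ can be written as $v+fx$, with a
complex vector field $v$ and a function $f$ on $X$. The form is $|v|^2-|f|^2$.
The flat connection is
\[
\nabla_\xi(v,f)=\bigl(\nabla^{LC}_\xi v+f\xi,\ df(\xi)+\langle v,\xi\rangle
\bigr).
\]
Identify $v$ with a 1-form, and let $\Delta$ be the Hodge Laplacian. On 1-forms
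it equals $(\nabla^{LC})^*\nabla^{LC}-1$. Differentiating once more, we get
\[
\Delta^\#_{\chi_0}(v,f)=\bigl(\Delta v-2\,df,\ \Delta f-2f+2\,d^*v\bigr).
\]
By the Hodge decomposition, $\Delta^\#_{\chi_0}$ is the orthogonal direct sum of
its restrictions to the following spaces:
\begin{itemize}
\item the space of pairs $(v,0)$ with $d^*v=0$;
\item the line spanned by $(0,1)$;
\item the planes spanned by $(d\psi,0)$ and $(0,\psi)$, where $\psi$ runs through
an orthonormal basis of eigenfunctions with $\Delta\psi=\mu\psi$, $\mu>0$.
\end{itemize}
On the line the eigenvalue is $-2=2(1-2)$. On the planes the operator has the
matrix
\[
\begin{pmatrix}\mu&-2\\2\mu&\mu-2\end{pmatrix}.
\]
Its eigenvalues are the numbers $\mu-2z$, where $z$ runs through the roots of
$z(1-z)=\mu$. We have $\Re(z)>0$ and $\mu-2z=s'(1-s')$ with $s'=z+1$. So all
eigenvalues on the line and the planes have the form $s'(1-s')$ with
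$\Re(s')>1$. None of them equals $s(1-s)$. Hence $u=(v,0)$, and
$[u,u]=\|v\|^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Suppose that the theorem is false. By Lemma \ref{divisor} there are
$\chi_k\to\chi_0$ in $\Hom(\Gamma,\U(N,1))$ such that $\Delta^\#_{\chi_k}$ has a
non-real eigenvalue $s_k(1-s_k)$ with $0\le\Re(s_k)\le1$.

We first transfer these operators to $E_{\chi_0}$. Choose
$\psi\in C^\infty_c(\bH^2)$ with $\sum_\gamma\psi(\gamma^{-1}x)=1$, and put
\[
M_k(x)=\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}x)\,\chi_k(\gamma)
\chi_0(\gamma)^{-1}.
\]
Then $M_k(\gamma x)=\chi_k(\gamma)M_k(x)\chi_0(\gamma)^{-1}$, and $M_k\to\Id$ in
$C^\infty$ on compact sets. Let $M_k^+$ be the adjoint with respect to
$[\cdot,\cdot]$. By equivariance, the spectrum of $M_k^+M_k$ is everywhere close
to $1$ for large $k$. So $M_k(M_k^+M_k)^{-1/2}$ defines an isomorphism
$E_{\chi_0}\to E_{\chi_k}$ which preserves the forms. The pull-backs of the flat
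connections converge in $C^\infty$ to the flat connection of $E_{\chi_0}$. Thus
$\Delta^\#_{\chi_k}$ becomes $\Delta^\#_{\chi_0}+B_k'$, where $B'_k$ is a first
order operator which is symmetric for $[\cdot,\cdot]$, and
$\|B_k'\Lambda^{-1}\|\to0$.

Let $u_k$ be an eigensection for $s_k(1-s_k)$ with $\|u_k\|=1$. Since the
eigenvalue is not real, $[u_k,u_k]=0$. We apply Proposition \ref{estimate} to
$P=\Delta^\#_{\chi_0}-1/4$ with $b=1/2$, which is allowed by Lemma \ref{anosov}.
It shows that $|\Im(s_k)|<T_0$ for large $k$. So the $s_k$ are bounded, and by
the elliptic estimate the $u_k$ are bounded in the Sobolev space of order $2$.
Passing to a subsequence, we may assume that $s_k\to s$ and that $u_k\to u$ in
the Sobolev space of order $1$. Then $0\le\Re(s)\le1$, and
\[
\Delta^\#_{\chi_0}u=s(1-s)u,\qquad\|u\|=1,\qquad[u,u]=0.
\]
This contradicts Lemma \ref{base}.
\end{proof}

\begin{thebibliography}{KLP}

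\bibitem[An]{An} N. Anantharaman, \emph{Spectral deviations for the damped wave
equation}, Geom. Funct. Anal. \textbf{20} (2010), 593--626.

\bibitem[BG]{BG} J. Bochi, N. Gourmelon, \emph{Some characterizations of
domination}, Math. Z. \textbf{263} (2009), 221--231.

\bibitem[BPS]{BPS} J. Bochi, R. Potrie, A. Sambarino, \emph{Anosov
representations and dominated splittings}, J. Eur. Math. Soc. \textbf{21}
(2019), 3343--3414.

\bibitem[De]{De} A. Deitmar, \emph{Geometric zeta functions with non-unitary
twists}, arXiv:2112.13566.

\bibitem[FT]{FT} F. Faure, M. Tsujii, \emph{Band structure of the Ruelle spectrum
of contact Anosov flows}, C. R. Math. Acad. Sci. Paris \textbf{351} (2013),
385--391.

\bibitem[FS]{FS} J. Frahm, P. Spilioti, \emph{Twisted Ruelle zeta function at
zero for compact hyperbolic surfaces}, arXiv:2105.13321.

\bibitem[Ga]{Ga} R. Gangolli, \emph{Zeta functions of Selberg's type for compact
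space forms of symmetric spaces of rank one}, Illinois J. Math. \textbf{21}
(1977), 1--41.

\bibitem[GLR]{GLR} I. Gohberg, P. Lancaster, L. Rodman, \emph{Indefinite linear
algebra and applications}, Birkh\"auser, Basel, 2005.

\bibitem[GW]{GW} O. Guichard, A. Wienhard, \emph{Anosov representations: domains
of discontinuity and applications}, Invent. Math. \textbf{190} (2012), 357--438.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{The spectral function of an elliptic
operator}, Acta Math. \textbf{121} (1968), 193--218.

\bibitem[Iv]{Iv} V. Ivrii, \emph{Accurate spectral asymptotics for elliptic
operators that act in vector bundles}, Funct. Anal. Appl. \textbf{16} (1982),
101--108.

\bibitem[KLP]{KLP} M. Kapovich, B. Leeb, J. Porti, \emph{A Morse lemma for
quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol.
\textbf{22} (2018), 3827--3923.

\bibitem[Kl]{Kl} G. Klein, \emph{Spectral asymptotics for the vectorial damped
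wave equation}, arXiv:2111.08982.

\bibitem[La]{La} F. Labourie, \emph{Anosov flows, surface groups and curves in
projective space}, Invent. Math. \textbf{165} (2006), 51--114.

\bibitem[LV]{LV} E. Lakshtanov, B. Vainberg, \emph{Sharp Weyl law for signed
counting function of positive interior transmission eigenvalues},
arXiv:1401.6213.

\bibitem[Le]{Le} J. Lewowicz, \emph{Lyapunov functions and topological
stability}, J. Differential Equations \textbf{38} (1980), 192--209.

\bibitem[Mk]{Mk} A. S. Markus, \emph{Introduction to the spectral theory of
polynomial operator pencils}, Transl. Math. Monogr. 71, Amer. Math. Soc., 1988.

\bibitem[Mu]{Mu} W. M\"uller, \emph{The Selberg trace formula for non-unitary
representations of the lattice}, arXiv:0906.3997; published as \emph{A Selberg
trace formula for non-unitary twists}, Int. Math. Res. Not. (2011), 2068--2109.

\bibitem[NS]{NS} F. Naud, P. Spilioti, \emph{On the spectrum of twisted
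Laplacians and the Teichm\"uller representation}, arXiv:2205.09540.

\bibitem[See]{See} R. T. Seeley, \emph{Complex powers of an elliptic operator},
Proc. Sympos. Pure Math. \textbf{10} (1967), 288--307.

\bibitem[Sh]{Sh} S. Shen, \emph{Complex valued analytic torsion and dynamical
zeta function on locally symmetric spaces}, arXiv:2009.03427.

\bibitem[Sj]{Sj} J. Sj\"ostrand, \emph{Asymptotic distribution of
eigenfrequencies for damped wave equations}, Publ. Res. Inst. Math. Sci.
\textbf{36} (2000), 573--611.

\bibitem[Sp]{Sp} P. Spilioti, \emph{Ruelle and Selberg zeta functions for
non-unitary twists}, arXiv:1506.04672.

\end{thebibliography}

\end{document}
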